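\documentclass[11pt]{amsproc}
\usepackage{amssymb}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\F{\mathcal F}
\newcommand\A{\mathcal A}
\newcommand\D{\mathcal D}
\newcommand\HH{\mathcal H}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\sgn}{\operatorname{sign}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{defn}[equation]{Definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\title{\textbf{Stability and the area of Lagrangians in K3 surfaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} \noindent
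We prove that Harder-Narasimhan filtrations in the Fukaya category of a
Ricci-flat K3 surface minimise area. If a graded Lagrangian is an iterated
extension of almost calibrated Lagrangians of decreasing phase, then its area
is at least the sum of the absolute values of their periods. A similar bound
holds for the integral of any nonnegative convex function of its phase. This is
the inequality between mass and volume predicted by mirror symmetry, with the
sharp constant. It holds for every K\"ahler class, and for Lagrangians of any
genus and any phase variation.

We also show that every vanishing cycle has a Harder-Narasimhan filtration by
special Lagrangian spheres, which therefore solves its Plateau problem in the
Fukaya category. For the spheres obtained by braiding an $A_k$-chain of
rational curves we compute the infimum of area in the Hamiltonian isotopy
class. It is the length of the corresponding plane arc, pulled tight.
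\end{abstract}

\maketitle

\section{Introduction}

A stability condition \cite{Br} gives each object $E$ of a triangulated
category a \emph{mass} $\sum|Z(A_i)|$, where the $A_i$ are the
Harder-Narasimhan factors of $E$. Thomas \cite{T2} constructed stability
conditions on the categories generated by $A_k$-chains of Lagrangian spheres,
as an algebraic model for a geometric expectation \cite{T1}, \cite{TY}: when one
tries to shrink a Lagrangian, it should break into special Lagrangians, and
these should be its Harder-Narasimhan factors. For this to be right, no
Hamiltonian deformation of the Lagrangian can have volume less than the mass.
Calibration only gives the bound $|\sum Z(A_i)|$, which is in general much
smaller.

This paper proves the required bound on K3 surfaces. Suppose that a graded
Lagrangian $L$, with phase function $\phi_L$, is an extension of almost
calibrated Lagrangians $A_i$ whose periods have phases
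$\phi_1\ge\dots\ge\phi_r$. We show in Theorem \ref{main} that
\begin{equation} \label{intro}
\int_Lf(\phi_L)\,dA\ \ge\ \sum_i|Z(A_i)|\,f(\phi_i)
\qquad\text{whenever}\quad f''+\pi^2f\ge0.
\end{equation}
Taking $f=1$ gives the bound on area. Theorem \ref{HN} supplies such
filtrations, by special Lagrangian spheres, for all vanishing cycles. In
Theorems \ref{twist} and \ref{braid} we show that the bound is the exact
infimum of area in the Hamiltonian isotopy classes of Seidel's knotted
Lagrangians and of the spheres in \cite{T2}. We do not construct a stability
condition on the whole Fukaya category, and we use neither its existence nor
mirror symmetry.

\section{Geometry background}

Let $X$ be a K3 surface with a Ricci-flat K\"ahler form $\omega$ and a
holomorphic 2-form $\Omega$, scaled so that
$\omega^2=(\Re\Omega)^2=(\Im\Omega)^2$. Our Lagrangians are closed, connected,
embedded and \emph{graded}. That is, $L$ is oriented and carries a function
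$\phi_L\colon L\to\R$ with $\Omega|_L=e^{i\pi\phi_L}dA$. Its period is
$Z(L)=\int_L\Omega$, and it is \emph{special} if $\phi_L$ is constant.

For $\theta\in\R$ write
\begin{equation} \label{rot}
e^{-i\pi\theta}\Omega=\alpha_\theta+i\beta_\theta .
\end{equation}
Hyperk\"ahler rotation gives a complex structure $J_\theta$ with K\"ahler form
$\alpha_\theta$ and holomorphic 2-form $\beta_\theta+i\omega$. Its smooth curves
are the special Lagrangians of phase $\theta$. If $N\subset H_2(X;\Z)$ is the
kernel of $[\omega]$, then
$$
\Pic(X,J_\theta)=\{v\in N:\ Z(v)\in e^{i\pi\theta}\R\}.
$$
We will need to perturb these structures. By the local Torelli theorem and
Yau's theorem \cite{BHPV}, three orthogonal real classes of equal square which
are close to $[\omega],[\Re\Omega],[\Im\Omega]$ are represented by a nearby
hyperk\"ahler triple. By Moser's theorem its first member can be taken to be any
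given form in the first class which is close to $\omega$.

Joyce \cite{Jo} has made the proposal of \cite{T1}, \cite{TY} into precise
conjectures about stability conditions and mean curvature flow, and Kontsevich
has proposed that mass should be thought of as least volume. In complex dimension one this
is the theory of geodesics on flat surfaces \cite{HKK}. For vector bundles on
curves the analogue of (\ref{intro}) is the inequality of Atiyah and Bott
\cite{AB}. In higher dimensions much is known for Lagrangians with enough
symmetry to reduce to curves \cite{TY}, \cite{LO}.

The closest earlier result is due to Yang Li \cite{Li}. He obtains phase and
volume bounds from a destabilising triangle of exact almost calibrated
Lagrangians in a Stein manifold, under transversality and positivity hypotheses
on holomorphic polygons. Kapota and Solomon \cite{KaS} construct
Harder-Narasimhan filtrations for positive Lagrangians, subject to
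continuation and termination conjectures. Stoppa \cite{St} relates stability to
special Lagrangian spheres on certain K3 surfaces, assuming a strong form of
homological mirror symmetry. Minimising area among Lagrangians in a homology
class \cite{SW} is a different problem, as our examples will show.

The idea of our proof is simple. An ample curve $G$ in $(X,J_\theta)$ is a
special Lagrangian, and a filtration of $L$ forces the Floer cohomology of $G$
with $L$ to be large. So $G$ meets $L$ often, and Crofton's formula turns this
into a lower bound for area, as in the argument of Kleiner and Oh \cite{Oh} for
$\R\mathbb P^n\subset\C\mathbb P^n$. Done naively this loses a constant factor,
because a random curve meets each small piece of $L$ with both signs. We remove
the loss by choosing the random curve with respect to a K\"ahler form which
has nearly rank one along $L$. A similar flexibility of K\"ahler forms along a
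real submanifold underlies the work of Duval and Sibony \cite{DS} on rational
convexity.

\section{The category}

Let $\F=\F(X,\omega)$ be the triangulated category of twisted complexes over the
Fukaya category of $X$, as constructed in \cite{Se3}; see also \cite{SS}. The
ground field is the Novikov field $\Lambda$, with complex coefficients and real
exponents, which is algebraically closed. For a generic almost complex
structure a graded Lagrangian bounds no holomorphic disc and meets no
holomorphic sphere, so with a spin structure it defines an object. The shift
$[1]$ adds 1 to the phase. We use the following standard facts.

\begin{itemize}
\item[(a)] Hamiltonian isotopic Lagrangians are isomorphic, and
$\Hom^*(L,L)=H^*(L;\Lambda)$. There is a duality
$\Hom^k(E,F)\cong\Hom^{2-k}(F,E)^*$. The class in $H_2(X)$ is additive on
triangles, and $\chi(E,F)=-[E]\cdot[F]$.
\item[(b)] If $L$ and $L'$ are transverse then $\Hom^*(L,L')$ is the cohomology
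of a complex generated by their intersection points. The degree $\mu(p)$ and the
intersection sign of such a point satisfy \cite{TY}, \cite{Jo}
\begin{equation} \label{deg}
0<\mu(p)+\phi_{L'}(p)-\phi_L(p)<2,\qquad \sgn(p)=(-1)^{\mu(p)+1}.
\end{equation}
\item[(c)] The Dehn twist $\tau_S$ about a Lagrangian sphere fits into a triangle
$$
\Hom^*(S,L)\otimes S\to L\to\tau_S(L).
$$
\end{itemize}

\begin{defn}
An object $E$ is an \emph{extension} of the ordered list $(A_1,\dots,A_r)$ if
there are triangles $E_{i-1}\to E_i\to A_i$ with $E_0=0$ and $E_r\cong E$.
\end{defn}

For general $\omega$ none of the $J_\theta$ is projective. The next Lemma lets
us move $\omega$ without losing a given extension. It is a form of Fukaya's
trick \cite{Fu}.

\begin{lem} \label{persist}
Take two lists of Lagrangians, all transverse and with no triple points.
Suppose that some object of $\F(X,\omega)$ is an extension of both. Then there
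are symplectic forms $\omega_n\to\omega$, with rational cohomology classes and
equal to $\omega$ near the Lagrangians, such that the same is true in
$\F(X,\omega_n)$.
\end{lem}

\begin{proof}
For each Lagrangian $K$ in the lists choose a small generic Hamiltonian
perturbation $K'$, and let $W$ be the union of all the $K$ and $K'$. The
hypothesis says that there are one-sided twisted complexes on the two lists,
and a closed morphism of degree zero between them, whose cone $Q$ has
$\Hom^*(K',Q)=0$ for every $K'$.

This involves only a directed subcategory, and so finitely many structure
constants. We may compute them without Hamiltonian terms, as series
$\sum_u\pm q^{\omega(u)}$ over holomorphic polygons with boundary on $W$. The
conditions on the twisted complexes and the morphism are polynomial equations
and rank conditions. So by Chevalley's theorem, whether they can be solved
depends only on which of finitely many integer polynomials
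$P_1,\dots,P_m$ in the structure constants vanish.

Let $\Gamma=\omega(H_2(X,W;\Z))$, a finitely generated group, and let
$e\colon\Gamma\to\R$ be the inclusion. For $e'\in\Hom(\Gamma,\R)$ near $e$, the
class $(e'-e)\circ\omega\in H^2(X,W;\R)$ is represented by a small closed form
vanishing near $W$. Adding this to $\omega$ gives a symplectic form $\omega'$
which tames all the almost complex structures used above. Its structure constants
are therefore obtained by the substitution $q^\gamma\mapsto q^{e'(\gamma)}$.

By Gromov compactness these series converge for all $e'$ in a neighbourhood of
$e$. On a smaller neighbourhood, then, the exponents $\gamma$ occurring in the
$P_j$ satisfy $e'(\gamma)\ge c|\gamma|-C$, for a norm $|\cdot|$ on $\Gamma\otimes\R$ and
constants $c,C>0$. So if $P_j\ne0$, its least exponent stays strictly least for
$e'$ near $e$, and $P_j$ stays nonzero. If $P_j=0$ it stays zero.

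Finally, $K'$ is still Hamiltonian isotopic to $K$. It is the graph of a closed
1-form over $K$, whose periods are areas of cylinders in $H_2(X,W)$. These vanish
for $\omega$, hence for $\omega'$. So the vanishing of all $\Hom^*(K',Q)$ again
implies $Q=0$. Now take homomorphisms $e_n\colon\Gamma\to\Q$ tending to $e$.
\end{proof}

\section{Stability}

\begin{defn} \label{ac}
A Lagrangian $A$ is \emph{almost calibrated of phase $\phi$} if
$Z(A)\in\R_{>0}e^{i\pi\phi}$ and $|\phi_A-\phi|<\frac12$ everywhere.

A \emph{Harder-Narasimhan filtration} of $E\in\F$ is an expression of $E$ as an
extension of special Lagrangians $(A_1,\dots,A_r)$ of phases
$\phi_1\ge\dots\ge\phi_r$. Its \emph{mass} is $\sum\Area(A_i)=\sum|Z(A_i)|$.
\end{defn}

\begin{thm} \label{main}
Let $E\in\F$ be an extension of $(A_1,\dots,A_r)$, where $A_i$ is almost
calibrated of phase $\phi_i$ and $\phi_1\ge\dots\ge\phi_r$. Suppose that $E$ is
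also an extension of arbitrary Lagrangians $(L_1,\dots,L_s)$. Then
$$
\sum_i|Z(A_i)|\,f(\phi_i)\ \le\ \sum_j\int_{L_j}f(\phi_{L_j})\,dA
$$
for every $f\in C^2(\R)$ with $f''+\pi^2f\ge0$. In particular
$\sum|Z(A_i)|\le\sum\Area(L_j)$.
\end{thm}

The proof occupies this section and the next. Write $L$ for the disjoint union
of the $L_j$, and $\phi$ for its phase function. It is enough to prove that for
every $\vartheta\in\R$,
\begin{equation} \label{polygon}
\sum_{\phi_i>\vartheta}|Z(A_i)|\sin\pi(\phi_i-\vartheta)\ \le\
\int_{\{\phi>\vartheta\}}\sin\pi(\phi-\vartheta)\,dA.
\end{equation}
Indeed, take $a$ less than all the phases. For $x\ge a$,
\begin{multline*}
f(x)=f(a)\cos\pi(x-a)+\frac{f'(a)}\pi\sin\pi(x-a)\\
+\frac1\pi\int_a^x\sin\pi(x-\vartheta)\,(f''+\pi^2f)(\vartheta)\,d\vartheta .
\end{multline*}
The first two terms contribute equally to the two sides of the Theorem, since
$\sum Z(A_i)=Z(L)$. The last term is controlled by (\ref{polygon}).

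Fix $\vartheta$ and put $\theta=\vartheta+\frac12$, so that
$\alpha_\theta|_L=\sin\pi(\phi-\vartheta)\,dA$. Let $l$ be the number of $i$ with
$\phi_i>\vartheta$. Then (\ref{polygon}) reads
\begin{equation} \label{goal}
\sum_{i\le l}\int_{A_i}\alpha_\theta\ \le\ \int_{\{\phi>\vartheta\}}\alpha_\theta,
\end{equation}
and all we will use about the phases of the $A_i$ is that
\begin{equation} \label{open}
\phi_{A_i}>\theta-1\quad(i\le l),\qquad\qquad\phi_{A_i}<\theta\quad(i>l).
\end{equation}

Let $G$ be a smooth $J_\theta$-curve transverse to all the Lagrangians, graded
to have phase $\theta$. Call a point $p\in G\cap L$ \emph{wrong} unless
$\sgn(p)\,\alpha_\theta|_L$ is positive at $p$. We first prove a discrete version
of (\ref{goal}).

\begin{lem} \label{morse}
Assume \emph{(\ref{open})}, and let $w(G)$ be the number of wrong points. Then
$$
\sum_{i\le l}[G]\cdot[A_i]\ \le\
\sum_{p\in G\cap L,\ \phi(p)>\vartheta}\sgn(p)\ +\ w(G).
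$$
\end{lem}

\begin{proof}
We bound the truncated Euler characteristic
$$
\chi_1(E)=\sum_{k\le1}(-1)^{k+1}\dim\Hom^k(G,E)
$$
from both sides. There is a triangle $E'\to E\to E''$ in which $E'$ is an
extension of the $A_i$ with $i\le l$, and $E''$ of the rest. By (\ref{deg}) and
(\ref{open}), $\Hom^k(G,E')=0$ for $k\ge3$ and $\Hom^k(G,E'')=0$ for $k\le0$.
So $\Hom^k(G,E')\to\Hom^k(G,E)$ is bijective for $k\le0$ and injective for
$k=1$. Therefore
$$
\chi_1(E)\ \ge\ \chi_1(E')\ =\ -\chi(G,E')+\dim\Hom^2(G,E')\ \ge\ [G]\cdot[E'].
$$

On the other hand $\chi_1$ is subadditive on triangles, by the long exact
sequence. With the Morse inequalities for the Floer complexes of the pairs
$(G,L_j)$, this gives
$$
\chi_1(E)\ \le\ \sum_{p\in G\cap L,\ \mu(p)\le1}\sgn(p).
$$
It remains to see that the conditions $\mu(p)\le1$ and $\phi(p)>\vartheta$ differ
only at wrong points. If $\phi(p)>\vartheta$ and $\mu(p)\ge2$, then (\ref{deg})
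forces $\mu(p)=2$ and $\phi(p)<\vartheta+\frac12$. So $\sgn(p)=-1$ while
$\alpha_\theta|_L>0$ at $p$. If $\phi(p)\le\vartheta$ and $\mu(p)\le1$, then
$\mu(p)=1$ and $\phi(p)>\vartheta-\frac12$. So $\sgn(p)=1$ while
$\alpha_\theta|_L\le0$ at $p$.
\end{proof}

\section{Curves with few intersections}

We now find curves with few wrong points. Until the proof of Theorem
\ref{main}, $(X,J,\alpha)$ can be any compact K\"ahler surface, and $L$ any
finite union of pairwise transverse closed oriented real surfaces in it. Wrong
points are defined using $\alpha$. We normalise $d^c$ by $d^ch=-dh\circ J$. Then
$dh\wedge d^ch$ is a semipositive $(1,1)$-form, with eigenvalues $|dh|^2$ and $0$
relative to $\alpha$.

\begin{lem} \label{rank}
For $0<\delta<\frac12$ there is a K\"ahler form $\alpha'$ in the class of $\alpha$ with
the following properties. It restricts to the same 2-form on $L$ as $\alpha$,
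and $\alpha'\le\alpha$ at all points of $L$. Outside a subset of $L$ of area at most
$\delta$, one of its eigenvalues relative to $\alpha$ is at most $2\delta$.
\end{lem}

\begin{proof}
Choose a conormal field along $L$ which vanishes near the multiple points,
has length at most $1-\delta$, and has length exactly $1-\delta$ outside a set of
area at most $\delta$. There is a smooth function $h$ on $X$ which vanishes on
$L$ and has this field as its differential there. Let $\rho\colon X\to[0,1]$ be
equal to 1 near $L$ and supported where $|dh|<1-\delta/2$. For small $t>0$ put
$$
\alpha'=\alpha-dd^c\big(\rho\,t^2\log\cosh(h/t)\big).
$$
The function $t^2\log\cosh(h/t)$ is $O(t)$ in $C^1$, so
$$
\alpha'=\alpha-\frac{\rho}{\cosh^2(h/t)}\,dh\wedge d^ch+O(t)
$$
uniformly on $X$. This is positive for small $t$. At points of $L$ we have
exactly $\alpha'=\alpha-dh\wedge d^ch$. Since $dh$ restricts to zero on $L$, the
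Lemma follows.
\end{proof}

\begin{prop} \label{curves}
Suppose that $[\alpha]=c\,c_1(H)$ for a line bundle $H$ and a real number $c>0$.
Fix $\epsilon>0$ and a Borel set $B\subset L$. For all large $k$ there is a
smooth probability measure on the linear system $|kH|$ for which
$$
\bigg|\,\frac ck\,\E\sum_{p\in G\cap B}\sgn(p)-\int_B\alpha\,\bigg|\le\epsilon,
\qquad\qquad\frac ck\,\E\,w(G)\le\epsilon .
$$
\end{prop}

\begin{proof}
Let $\gamma$ be a semipositive $(1,1)$-form at a point of $L$, and let $\xi$ be the
unit tangent bivector of $L$ there. Take a centred, circularly symmetric complex
Gaussian $(1,0)$-covector $a$ with $\E\big(\frac i2a\wedge\bar a\big)=\gamma$,
and define
$$
D(\gamma)=\E\,\big|\tfrac i2(a\wedge\bar a)(\xi)\big|.
$$
We can write $a$ as the Hermitian square root of $\gamma$ applied to a standard
Gaussian. So $D$ is continuous and homogeneous of degree one. If $\gamma$ has
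rank one then $a$ is a random multiple of a fixed covector, and
$D(\gamma)=|\gamma(\xi)|$. By uniform continuity on the set
$0\le\gamma\le\alpha$, the form of Lemma \ref{rank} therefore satisfies
\begin{equation} \label{small}
\int_L\big(D(\alpha')-|\alpha(\xi)|\big)\,dA<\epsilon/2
\end{equation}
once $\delta$ is small. Fix such an $\alpha'$.

Give $H$ a Hermitian metric with Chern form $\alpha'/c$. An $L^2$-orthonormal
basis of $H^0(kH)$ embeds $X$ in projective space. Let $\gamma_k$ be the pullback
of the Fubini-Study form, in the class $kc_1(H)$. By Tian's theorem \cite{Ti},
\cite{Ze}, $c\gamma_k/k\to\alpha'$ uniformly.

Let $G$ be the zero set of a standard Gaussian section $s$. Near any point $p$
we can choose a holomorphic frame in which $s(p)$ is a standard complex
Gaussian independent of $ds(p)$. In this frame
$\E\big(\frac i{2\pi}ds\wedge d\bar s\big)=\gamma_k$ at $p$. So by the Kac-Rice
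formula \cite{AW}, which here is Crofton's formula, the points of $G\cap L$ have
expected density $D(\gamma_k)$, and expected signed density $\gamma_k(\xi)$.
The first estimate follows for large $k$.

The points of sign $\pm1$ have expected density
$\frac12(D(\gamma_k)\pm\gamma_k(\xi))$. So, writing $\gamma=c\gamma_k/k$, the
expected density of wrong points is at most $k/c$ times
$$
D(\gamma)-|\alpha(\xi)|+|\gamma(\xi)-\alpha(\xi)|.
$$
This converges uniformly to the integrand of (\ref{small}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We must show that (\ref{open}) implies (\ref{goal}). First suppose that
$[\alpha_\theta]$ is a real multiple of an integral class. Then
$[\alpha_\theta]=c\,c_1(H)$ for an ample line bundle $H$ on $(X,J_\theta)$. For
large $k$, almost every $G\in|kH|$ is smooth, connected and transverse to all the
Lagrangians, and
$$
\frac ck\,[G]\cdot[A_i]=\int_{A_i}\alpha_\theta.
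$$
Average Lemma \ref{morse} over $G$, using Proposition \ref{curves} with
$B=\{\phi>\vartheta\}$. This gives (\ref{goal}) up to $2\epsilon$, and $\epsilon$
is arbitrary.

In general, note that (\ref{open}) is an open condition. Also both sides of
(\ref{goal}) vary continuously with the Lagrangians and the hyperk\"ahler
structure, because the integrand on the right vanishes where
$\phi=\vartheta$. So after a small Hamiltonian perturbation we may assume the
Lagrangians are in general position, and take forms $\omega_n$ as in Lemma
\ref{persist}. Rational vectors are dense in $[\omega_n]^\perp$. We can therefore
complete $\omega_n$ to hyperk\"ahler structures
$(\omega_n,\Omega_n)\to(\omega,\Omega)$ in which the class of
$\Re(e^{-i\pi\theta}\Omega_n)$ is a real multiple of an integral class. We have
proved (\ref{goal}) for these, and we let $n\to\infty$.
\end{proof}

\begin{cor} \label{plateau}
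Suppose that $E$ has a Harder-Narasimhan filtration, of mass $m$. Then $m$ is
the minimum of $\sum\Area(L_j)$ over all ways of writing $E$ as an extension of
Lagrangians $L_j$. In any minimiser all the $L_j$ are special.
\end{cor}

\begin{proof}
Only the last statement needs proof. In a minimiser each $L_j$ minimises area
in its Hamiltonian isotopy class. Its mean curvature is $\pi J\nabla\phi_{L_j}$,
where $J$ is the complex structure of $(X,\omega,\Omega)$. So the first
variation under a Hamiltonian extending $\phi_{L_j}$ is
$\pm\pi\int|\nabla\phi_{L_j}|^2$, and $\phi_{L_j}$ is constant.
\end{proof}

\section{Deforming the complex structure}

In this section we produce Harder-Narasimhan filtrations by varying $\Omega$
with $\omega$ fixed. Theorem \ref{main} provides the a priori bound which makes
this possible.

Let $\HH$ be the space of forms $\Omega$ which complete $\omega$ to a
hyperk\"ahler structure, with the $C^\infty$ topology. We use the term
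\emph{vanishing cycle} for a Lagrangian sphere which, after a Hamiltonian
isotopy, is special for some member of the connected component of $\HH$
containing $\Omega$. For that member it is a $(-2)$-curve in a rotated complex
structure, and so can be contracted to a node.

\begin{thm} \label{HN}
Every vanishing cycle $V$ has a Harder-Narasimhan filtration by special
Lagrangian spheres. Their total area is the least total area of any list of
Lagrangians of which $V$ is an extension.
\end{thm}

We start with some algebra. If $A$ and $B$ are special then (\ref{deg}), applied
to small perturbations, gives
\begin{equation} \label{vanish}
\Hom^k(A,B)=0\quad\text{unless}\quad0\le k+\phi_B-\phi_A\le2.
\end{equation}
If they are distinct and have the same phase, then only $\Hom^1$ can be nonzero.
To see this, make them transverse by a Hamiltonian isotopy which, near each
intersection point, is a translation in holomorphic Darboux coordinates. They
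remain special there, and (\ref{deg}) applies.

Let $\D(\theta)\subset\F$ be the triangulated subcategory generated by the
smooth rational $J_\theta$-curves, graded to have phase $\theta$. By what we have
just seen, their extensions form the heart $\A(\theta)$ of a bounded t-structure
on $\D(\theta)$. It has finite length, and the curves are its simple objects.

Call $E$ \emph{rigid} if $\Hom^1(E,E)=0$. The following is Mukai's Lemma.

\begin{lem} \label{mukai}
If $A\to E\to B$ is a triangle with $\Hom(A,B)=0$ and $E$ rigid, then $A$ and $B$
are rigid.
\end{lem}

\begin{proof}
By duality $\Hom^2(B,A)=0$, so any $a\colon A\to A[1]$ extends to a map
$E\to A[1]$. Its composite with $A[1]\to E[1]$ is zero, so it factors through
$B$. Then $a$ factors through a map $A\to B$, so $a=0$. The argument for $B$ is
dual.
\end{proof}

A \emph{root} is a class $\delta\in N$ with $\delta^2=-2$. Choose $\theta$ with
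$Z(\delta)\in e^{i\pi\theta}\R$. By Riemann-Roch one of $\pm\delta$ is effective
for $J_\theta$, so $Z(\delta)\ne0$. The intersection form is negative definite on
the orthogonal complement of $[\omega],[\Re\Omega],[\Im\Omega]$. So only
finitely many roots have $|Z(\delta)|\le C$, and this holds uniformly for
$\Omega$ in a compact set.

Call $\Omega$ \emph{generic} if linearly independent classes $v,w\in N$ always have
$\R$-linearly independent periods. This excludes countably many proper analytic
subsets of the period domain, so generic points are dense in $\HH$. If $\Omega$ is
generic and $\delta$ is a root with $Z(\delta)\in\R_{>0}e^{i\pi\theta}$, then
$\Pic(X,J_\theta)=\Z\delta$. So $\delta$ is the class of a unique smooth rational
$J_\theta$-curve. In particular every root is the class of a vanishing cycle.

For the next two results, fix $\Omega\in\HH$, a phase $\theta$, and generic
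$\Omega_n\to\Omega$. The \emph{degree} of a class in $\Pic(X,J_\theta)$ is its
$\alpha_\theta$-area. For a root $\delta\in\Pic(X,J_\theta)$ of positive degree, let
$S_n(\delta)$ be the $\Omega_n$-special sphere in the class $\delta$, graded so
that its phase tends to $\theta$.

\begin{prop} \label{limit}
$S_n(\delta)\in\A(\theta)$ for large $n$.
\end{prop}

\begin{proof}
It is enough to show that $S_n(\delta)\in\D(\theta)$. Indeed, by (\ref{vanish})
it has no morphisms of negative degree to or from the simple objects of
$\A(\theta)$, so it then lies in the heart.

Write $J=J_\theta$ and $\eta=\beta_\theta+i\omega$. We prove the following by
induction on the degree of $\delta$. Suppose that $\eta_n\to\eta$ are holomorphic
2-forms for complex structures $J_n$, with $\Im\eta_n=\omega$ and
$\Pic(X,J_n)=\Z\delta$. Then the rational curve $S_n$ of $J_n$ lies in
$\D(\theta)$ for large $n$. After applying diffeomorphisms which tend to the
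identity, the $J_n$ are fibres of the Kuranishi family of $J$.

Since $\delta$ is $J$-effective and $\delta^2<0$, there is a smooth rational
$J$-curve $C$ with $C\cdot\delta<0$. If $\delta=[C]$ then $S_n$ is the
deformation of $C$. It is a nearby Lagrangian sphere, so it is Hamiltonian
isotopic to $C$.

Otherwise, let $s$ be the reflection in $[C]$. The root
$s\delta=\delta+(C\cdot\delta)[C]$ has smaller degree than $\delta$. It is still
effective. For if $-s\delta$ were effective, then $\delta-s\delta$ would decompose a
multiple of $C$ into two effective classes. As multiples of $C$ do not move,
this would force $\delta=[C]$.

Now we use the elementary modification of Burns and Rapoport \cite{BR}. The
reflection $s$ acts on the base of the Kuranishi family, and lifts to a
bimeromorphic involution of the total space. This involution is biholomorphic
away from the deformations of $C$, and is the identity on the rest of the central
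fibre. Between fibres to which $C$ does not deform it induces $s$ on homology. We
obtain holomorphic forms $\eta_n'\to\eta$, for complex structures $J_n'$ with
Picard group $\Z s\delta$, and biholomorphisms
$$
\psi_n\colon(X,J_n')\to(X,J_n),\qquad\psi_n^*\eta_n=\eta_n',
$$
which tend smoothly to the identity on compact subsets of $X\setminus C$. Since
$s$ fixes $[\omega]$, Moser's theorem lets us assume that $\Im\eta_n'=\omega$.
Thus $\psi_n$ preserves $\omega$, and takes the rational curve $S_n'$ of $J_n'$ to
$S_n$. By induction $S_n'\in\D(\theta)$.

Away from a small neighbourhood of $C$, the graph of $\psi_n$ is described by a
small closed 1-form. This form is exact, as $H^1(X\setminus C;\R)=0$. Cutting off a
primitive shows that $\psi_n$ is Hamiltonian isotopic to a symplectomorphism
supported in a Weinstein neighbourhood of $C$. By \cite{Se1}, every compactly
supported symplectomorphism of $T^*S^2$ is isotopic to a power of the Dehn twist.
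So $S_n\cong\tau_C^m(S_n')$ up to shift, for some $m\in\Z$. This lies in
$\D(\theta)$ by (c).
\end{proof}

\begin{prop} \label{deform}
Let $E\in\A(\theta)$ be rigid. For large $n$ it has a Harder-Narasimhan
filtration for $\Omega_n$, by spheres whose phases tend to $\theta$.
\end{prop}

\begin{proof}
Let $d$ be the degree of $E$. We work in the Serre subcategory of $\A(\theta)$
generated by the finitely many rational curves of degree at most $d$. For large
$n$ it contains all the $S_n(\delta)$ of degree at most $d$, by Proposition
\ref{limit}. The period $Z_n$ of $\Omega_n$ is a stability function on it, with
phases close to $\theta$. As the category has finite length, every object has the
usual filtration by $Z_n$-semistable objects. If the object is rigid then so are
its semistable factors, by Lemma \ref{mukai}. It is therefore enough to prove the
following in degrees at most $d$.
\begin{itemize}
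\item[(i)] Each $S_n(\delta)$ is $Z_n$-stable.
\item[(ii)] Each rigid $Z_n$-semistable object is an extension of copies of a single
$S_n(\delta)$.
\end{itemize}
Suppose that both hold in degrees less than $d'$. We prove them in degree $d'$.

If $S_n(\delta)$ were not semistable, its maximal destabilising subobject would
be rigid and semistable of smaller degree. By (ii) it would contain a special
sphere of greater phase than $S_n(\delta)$, contradicting (\ref{vanish}). So
$S_n(\delta)$ is semistable. Since $\Omega_n$ is generic and $\delta$ is
primitive, it is stable.

Now let $F$ be rigid and semistable, so that $[F]^2=-2\dim\Hom(F,F)<0$. By
genericity, the class of each stable factor $F'$ is a positive multiple of $[F]$.
But $[F']^2\ge-2$, because $\Hom(F',F')=\Lambda$, and the intersection form is
even. So all the $F'$ have the same class, which is a root $\delta$. As
$\chi(F',S_n(\delta))=2$, there is a nonzero morphism in one direction between
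$F'$ and $S_n(\delta)$. They are stable of the same phase, so they are
isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{HN}]
Call $\Omega\in\HH$ \emph{good} if $V$ has a Harder-Narasimhan filtration by
$\Omega$-special spheres. Our component contains a good point by definition. We
show that the good points form an open and closed set.

Suppose that $\Omega$ is good. Collecting factors of equal phase writes $V$ as an
extension of objects $E_j\in\A(\theta_j)$ with $\theta_j$ strictly decreasing. The
sphere $V$ is rigid, so the $E_j$ are rigid by (\ref{vanish}) and Lemma
\ref{mukai}. Proposition \ref{deform} now shows that all generic points in some
neighbourhood of $\Omega$ are good.

Conversely, suppose that $\Omega$ is a limit of generic good points $\Omega_n$. By
Theorem \ref{main}, the mass of $V$ for $\Omega_n$ is at most the corresponding
area of $V$, so it is bounded. Hence the factors have classes in a finite set of
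roots, and their number is bounded. Their phases lie between the minimum and
maximum of $\phi_V$, as we see by taking $f$ to be convex, nonnegative, and zero
exactly on that interval. So along a subsequence the list of classes is constant,
and the phases converge to limits $\theta_1\ge\dots\ge\theta_r$. By Proposition
\ref{limit} the $i$th factor eventually lies in $\A(\theta_i)$. Refining each
factor into simple objects shows that $\Omega$ is good.

Since generic points are dense, these two statements make the good set open and
closed. The claim about area is Corollary \ref{plateau}.
\end{proof}

\section{Examples}

Write $a(L)$ for the infimum of area over the Hamiltonian isotopy class of $L$ in
$X$. We compute it for two families of Lagrangians, in both of which it equals
the mass. All curves in this section are $J_0$-holomorphic and have phase 0.

\begin{thm} \label{twist}
Let $S$ be a smooth rational curve, and let $C$ be a smooth curve of any genus
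meeting $S$ transversely in $s>0$ points. Then for all $n\in\Z$,
$$
a(\tau_S^nC)=\Area(C)+|n|\,s\Area(S).
$$
\end{thm}

\begin{proof}
We have $\Hom^*(S,C)=\Lambda^s[-1]$ and $\tau_S(S)\cong S[-1]$. So by (c), for
$n>0$ the objects $\tau_S^nC$ and $\tau_S^{-n}C$ are extensions of
$$
\big(C,\ S^{\oplus s},\ S[-1]^{\oplus s},\dots,S[1-n]^{\oplus s}\big)
\quad\text{and}\quad
\big(S[n-1]^{\oplus s},\dots,S^{\oplus s},\ C\big)
$$
respectively. The phases decrease in both lists, so Theorem \ref{main} gives the
lower bound.

For the upper bound, choose a Weinstein neighbourhood of $S$ in which $C$ consists
of $s$ cotangent fibres. The twist $\tau_S^n$ follows the unit speed geodesic
flow of the round metric for a time which varies monotonically from $n\pi$, at the
zero section, to $0$. So the projection of a twisted fibre to $S$ covers almost
every point $|n|$ times. Conjugate the twist by fibrewise scaling, so as to
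shrink its support to $S$. The twisted part of each fibre then converges in
$C^1$, as a parametrised surface, to its projection. Its area therefore tends to
$|n|\Area(S)$.
\end{proof}

For even $n$ these are the knotted Lagrangians of \cite{Se2}. They are smoothly
isotopic to $C$, so the smooth isotopy class only gives the bound $\Area(C)$.

Now let $C_1,\dots,C_k$ be an $A_k$-chain of smooth rational curves. Mark real
points $t_0<\dots<t_k$ in $\C$ with $t_i-t_{i-1}=\Area(C_i)$. An embedded arc
$\gamma$ which joins two marked points and avoids the others defines a Lagrangian
sphere
$$
L_\gamma=\{|x|=|y|,\ t\in\gamma\}\ \subset\ \Big\{xy=\prod_i(t-t_i)\Big\},
$$
as in \cite{KS}, \cite{T2}. Weinstein's theorem identifies a neighbourhood of the
spheres over the segments $[t_{i-1},t_i]$ with a neighbourhood of
$\bigcup C_i$. Moving $\gamma$ close to $[t_0,t_k]$, we obtain a
Hamiltonian isotopy class of spheres $L_\gamma\subset X$. These classes form the
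orbit of $C_1$ under the braid group generated by the $\tau_{C_i}$.

\begin{thm} \label{braid}
$a(L_\gamma)$ is the infimum of the Euclidean lengths of the arcs isotopic to
$\gamma$.
\end{thm}

\begin{proof}
Put $\gamma$ in minimal position with respect to vertical lines through the
midpoints of the segments, and let it cross the $i$th line $n_i$ times. The infimum
of length is then $\sum n_i\Area(C_i)$.

By intrinsic formality \cite{ST}, the $C_i$ generate a copy of the category
$D^2_k$ of \cite[Section 3]{T2}. By (c) and \cite[Section 4]{KS}, $L_\gamma$ is
isomorphic there to a twisted complex with one shifted copy of $C_i$ for each
crossing of the $i$th line. The components of its differential are morphisms of
degree 1 or 2 between the $C_i$. A component from $C_i[a]$ to $C_j[b]$ has degree
$1+b-a$, so $b\ge a$. Ordering the terms by decreasing shift therefore gives a
Harder-Narasimhan filtration, and Theorem \ref{main} gives the lower bound.

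For the upper bound, flatten $\gamma$. We can arrange that its length inside
small discs about the marked points is small, and that outside them it consists
of $n_i$ strands $C^1$-close to the $i$th segment, for each $i$. Near $t_i$ the
circle $|x|=|y|$ has length $O(|t-t_i|^{1/2})$, and the lift of a unit speed path
has speed $O(|t-t_i|^{-1/2})$. So the area over the discs is small. The area over
the strands is close to $\sum n_i\Area(C_i)$.
\end{proof}

We end with two questions that we have not answered. The first is whether
$a(V)$ equals the mass for every vanishing cycle. By Theorem \ref{HN}, what
remains is to realise the filtration by a Hamiltonian isotopy; mean curvature
flow should do this if the conjectures of \cite{Jo} hold. The second is whether
every Lagrangian has a Harder-Narasimhan filtration. In general the factors
should be singular, so the category would have to be enlarged. Lemma
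\ref{morse} uses only their homology classes and the vanishing of their Floer
cohomology with special Lagrangians in certain degrees, so we expect the bound to
extend to them.

\end{document}
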